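\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=4pt}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{ThmIntro}{Theorem}
\renewcommand{\theThmIntro}{\Alph{ThmIntro}}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{DefIntro}[ThmIntro]{Definition}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[Boij--S\"oderberg theory for differential modules]{Boij--S\"oderberg theory for differential modules and torus actions}
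\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boij--S\"oderberg theory describes the Betti tables of finite length graded modules over a polynomial ring, up to scalar multiples. Banks conjectured a corresponding description for minimal resolutions of differential modules, and proved it in one variable.

\medskip\noindent
We prove the conjecture in any number of variables, over any field, and for periodic complexes of any period and degree. For differential modules of degree zero we also find inequalities defining the cone of Betti vectors, and a decomposition into pure vectors which is unique.

\medskip\noindent
As an application, if an $n$-torus acts almost freely on a finite complex of dimension $h$, then the sum of the rational Betti numbers is at least $\sqrt{2}\exp\big(n^2/(h+n+1)\big)$.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

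This paper determines, up to scalar multiples, the graded ranks of minimal free resolutions of differential modules with finite length homology over a polynomial ring. This settles a conjecture of Banks \cite{Banks}.

For modules, the answer was conjectured by Boij--S\"oderberg \cite{BS}: the Betti table of a finite length module is a positive combination of the tables of pure resolutions. Eisenbud--Fl{\o}ystad--Weyman constructed pure resolutions in characteristic zero \cite{EFW}, Eisenbud--Schreyer proved the conjectures in full \cite{ES}, and Eisenbud--Erman extended the theory to bounded complexes \cite{EE}.

A differential module has no homological grading, so it has a Betti vector in place of a Betti table. The ranks of free differential modules were studied by Avramov--Buchweitz--Iyengar \cite{ABI}, and minimal free resolutions by Brown--Erman \cite{BE}. Iyengar--Walker showed that the ranks can be unexpectedly small \cite{IW}. Banks conjectured that pure resolutions nevertheless span the cone of Betti vectors, constructed a pairing with coherent sheaves in support of this, and proved the case of one variable \cite{Banks}. To our knowledge, the conjecture has been open in two or more variables.

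Our setting is close to that of Holm--J{\o}rgensen \cite{HJ}. They treat complexes, periodic complexes, and differential modules as diagrams of different shapes. In each shape, a minimal resolution is obtained by splitting off a maximal contractible part, and minimality is tested one vertex at a time; see \cite[thms.\ B and 2.1]{HJ}. Minimal free resolutions are a graded, projective counterpart of this. Since the test is local, a minimal resolution shaped like a cycle stays minimal when the cycle is unfolded to a line. A long segment of the line can be closed off to a bounded complex, and \cite{EE} applies to that complex. The error made at the two ends is independent of the length of the segment, so it disappears on averaging.

The following notation is used throughout.
\begin{itemize}
\setlength\itemsep{4pt}
\item $\Bbbk$ is a field, $S=\Bbbk[x_1,\dots,x_n]$ with $n\geqslant1$, and $\fm=(x_1,\dots,x_n)$. In the $\BZ$-grading of $S$, each variable has degree $1$.
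\item $m\geqslant1$ and $a$ are integers, $\Gamma=\BZ^2/\BZ(m,a)$, and $[i,j]$ is the class of $(i,j)$. In the $\Gamma$-grading of $S$, each variable has degree $[0,1]$.
\item $\delta_x$ is the function with value $1$ at $x$ and $0$ elsewhere.
\item A \emph{degree sequence} is a sequence of integers $d=(d_0<\dots<d_n)$. Its \emph{weights} are
\[
 w_i(d)=\prod_{l\neq i}|d_i-d_l|^{-1}.
\]
\end{itemize}

\begin{center}{\bf Betti vectors}\end{center}

\begin{DefIntro}\label{def:A}
\begin{enumerate}
\item A \emph{differential module of type $(m,a)$} is a finitely generated $\Gamma$-graded $S$-module $D$ with an $S$-linear endomorphism $\partial$ of degree $[-1,0]$ such that $\partial^2=0$. Its homology is $\Ho(D)=\Ker\partial/\Image\partial$.
\item A \emph{minimal resolution} of $D$ is a quasi-isomorphism $F\to D$ of differential modules of type $(m,a)$, where $F$ is graded free and $\partial F\subseteq\fm F$.
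\item The \emph{Betti vector} of $D$ is the function on $\Gamma$ given by $\beta(D)_\gamma=\dim_\Bbbk(F/\fm F)_\gamma$.
\item The \emph{pure vectors} are
\[
 \pi(p,d)=\sum_{i=0}^n w_i(d)\,\delta_{[p+i,d_i]},
\]
where $p$ is an integer and $d$ a degree sequence.
\end{enumerate}
\end{DefIntro}

Proposition \ref{pro:minimal} shows that $\beta(D)$ is well defined. For $m=1$ we identify $\Gamma$ with $\BZ$ by $[i,j]\mapsto j-ia$. This gives the differential modules $D\to D(a)$ of degree $a$, and the Betti vectors, of \cite{Banks} and \cite{BE}. Larger values of $m$ give $m$-periodic complexes.

\begin{center}{\bf The cone of Betti vectors}\end{center}

The conjecture of Banks is the case $m=1$ of our first theorem.

\begin{ThmIntro}\label{thm:rays}
\begin{enumerate}
\item Let $D$ be a differential module of type $(m,a)$ with finite length homology. Then $\beta(D)$ is a non-negative rational combination of pure vectors.
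\item Each pure vector has a positive multiple of the form $\beta(M)$, where $M$ is a finite length module with a pure resolution, equipped with the zero differential.
\end{enumerate}
\end{ThmIntro}

The theory for modules also provides inequalities for the cone and a simplicial subdivision of it. We obtain both for differential modules of degree zero, that is, of type $(1,0)$. Here the pure vectors are $\pi(d)=\sum_i w_i(d)\delta_{d_i}$. Following Sturmfels \cite[ch.\ 14]{Sturmfels}, call a list $d^1,\dots,d^t$ of distinct degree sequences \emph{sorted} if
\[
 d^1_0\leqslant\dots\leqslant d^t_0\leqslant d^1_1\leqslant\dots\leqslant d^t_1\leqslant\dots\leqslant d^1_n\leqslant\dots\leqslant d^t_n.
\]

\begin{ThmIntro}\label{thm:fan}
For a finitely supported function $\beta\colon\BZ\to\BQ_{\geqslant0}$, the following are equivalent.
\begin{enumerate}
\item A positive multiple of $\beta$ is the Betti vector of a differential module of degree zero with finite length homology.
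\item For all integers $j,r_1,\dots,r_{n-1}$, not necessarily distinct,
\begin{equation}\label{equ:polygon}
 \beta_j\prod_{k=1}^{n-1}|j-r_k|\;\leqslant\;\sum_{l\neq j}\beta_l\prod_{k=1}^{n-1}|l-r_k|.
\end{equation}
\item $\beta=\sum_{s=1}^t\lambda_s\pi(d^s)$ for a sorted list $d^1,\dots,d^t$ and positive rational numbers $\lambda_s$.
\end{enumerate}
The expression in \textup{(iii)} is unique.
\end{ThmIntro}

Sorted lists also index the simplices of the standard triangulation of a hypersimplex; see \cite{LP}. Hence the Betti vectors supported in $N\geqslant n+1$ given degrees span a simplicial fan with the combinatorics of that triangulation, for the $(n+1)$-subsets of an $N$-set.

\begin{center}{\bf Torus actions}\end{center}

Let $T=(S^1)^n$. By an \emph{almost free $T$-complex} we mean a non-empty finite $T$-CW complex $X$ with finite stabilisers. An example is a compact manifold with a smooth, locally free action. Let $b(X)$ be the function $i\mapsto\dim\Ho^i(X;\BQ)$. For an integer $s$ and a degree sequence $d$ with $d_0=0$, set
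\[
 \theta(s,d)=\sum_{i=0}^n w_i(d)\,\delta_{s+2d_i-i}.
\]
Theorem \ref{thm:rays} for type $(2,1)$ gives a restriction on $b(X)$, which is asymptotically the only one in degrees at least two.

\begin{ThmIntro}\label{thm:torus}
\begin{enumerate}
\item If $X$ is an almost free $T$-complex, then $b(X)$ is a non-negative rational combination of vectors $\theta(s,d)$ with $s\geqslant0$.
\item Let $b$ be a non-negative rational combination of vectors $\theta(s,d)$ with $s\geqslant2$. There are a vector $v$, an integer $q\geqslant1$, and finite free $T$-CW complexes $X_N$ such that $b(X_N)=v+Nqb$ for all $N\geqslant1$.
\end{enumerate}
\end{ThmIntro}

Halperin proposed the lower bound $2^n$ for $\dim\Ho^*(X;\BQ)$ in \cite{Halperin}. Its analogue for differential graded modules fails by \cite{IW}. The bounds we know of which hold for all $X$ are linear in $n$; see Allday--Puppe \cite{AP} and Amann \cite{Amann}. Walker's bound $2^n|\chi(X/T)|/\dim\Ho^*(X/T;\BQ)$ depends on the Euler characteristic of the orbit space \cite{Walker}. Closest to our approach is Zoller \cite{Zoller}, who used Boij--S\"oderberg theory for modules to improve the linear bounds in terms of the dimension of $X$. Theorem \ref{thm:torus} controls the whole of $b(X)$, and gives the following.

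\begin{ThmIntro}\label{thm:bound}
Let $X$ be an almost free $T$-complex, let $h$ be the largest integer with $\Ho^h(X;\BQ)\neq0$, and set $r=\lfloor(h-n)/2\rfloor$.
\begin{enumerate}
\item We have $r\geqslant0$ and
\[
 \dim\Ho^*(X;\BQ)\;\geqslant\;\sqrt{2\binom{2n+r}{n}\Big/\binom{n+r}{n}}\;\geqslant\;\sqrt2\,\exp\Big(\frac{n^2}{h+n+1}\Big).
\]
\item Let $g$ be the least odd integer with $\Ho^g(X;\BQ)\neq0$. If $h-n<2g$, then $\dim\Ho^*(X;\BQ)\geqslant2^n$.
\end{enumerate}
\end{ThmIntro}

The first bound is $2^{n-o(n)}$ if $h=n+o(n)$. It is exponential in $n$ if $h=O(n)$, and superpolynomial if $h=o(n^2/\log n)$. We know of no earlier bound with these properties. It gives no improvement when $h$ is much larger than $n^2$.

\begin{center}{\bf Structure of the paper}\end{center}

Section \ref{sec:prelim} treats minimal resolutions and their unfoldings, and sets up some combinatorics. Theorems \ref{thm:rays} and \ref{thm:fan} are proved in Section \ref{sec:main}, and Theorems \ref{thm:torus} and \ref{thm:bound} in Section \ref{sec:torus}. Appendix \ref{app:small} illustrates the results in one and two variables.

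\section{Preliminary results}\label{sec:prelim}

This section collects the tools for the main proofs.

A \emph{free complex} is a possibly unbounded chain complex $C$ of finitely generated $\BZ$-graded free $S$-modules, with differentials of internal degree zero. Its Betti table is
\[
 \beta_{i,j}(C)=\dim_\Bbbk\Ho_i(C\otimes_S\Bbbk)_j.
\]
We say that $C$ has \emph{finite length homology} if each $\Ho_i(C)$ has finite length. Note that $\Ho_i(C)$ and $\beta_{i,j}(C)$ depend only on $C_{i+1}\to C_i\to C_{i-1}$.

We rely on the following two results, valid over any field. The first is \cite[thm.\ 0.1]{ES}. The second is the finite length case of the decomposition theorem \cite[thm.\ 3.1]{EE}.

\begin{Theorem}[Eisenbud--Schreyer, Eisenbud--Erman]\label{thm:quoted}
\begin{enumerate}
\item For each degree sequence $d$, there is a finite length graded $S$-module whose minimal free resolution has as Betti table a positive multiple of $\sum_iw_i(d)\delta_{(i,d_i)}$.
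\item The Betti table of a bounded free complex with finite length homology is a non-negative rational combination of tables $\sum_iw_i(d)\delta_{(p+i,d_i)}$, where $p$ is an integer and $d$ a degree sequence.
\end{enumerate}
\end{Theorem}

The \emph{unfolding} of a differential module $D$ of type $(m,a)$ is the complex $\widetilde D$ of $\BZ$-graded modules given by $(\widetilde D_i)_j=D_{[i,j]}$, with differential $\partial$. The map $j\mapsto[i,j]$ is injective, and $D=\widetilde D_0\oplus\dots\oplus\widetilde D_{m-1}$ as an $S$-module. In particular, Nakayama's Lemma and Hilbert's Syzygy Theorem apply to $\Gamma$-graded modules. Unfolding commutes with homology.

The next proposition is a finitely generated, projective counterpart of \cite[thm.\ B]{HJ}. Versions of it appear in \cite{ABI} and \cite{BE}; see also \cite{Stai} for resolutions of periodic complexes. We include a proof covering all types.

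\begin{Proposition}\label{pro:minimal}
Let $D$ be a differential module of type $(m,a)$, and let $K$ be the Koszul complex on $x_1,\dots,x_n$.
\begin{enumerate}
\item $D$ has a minimal resolution $F\to D$.
\item For each minimal resolution, $\widetilde F$ is a free complex and
\[
 \dim_\Bbbk(F/\fm F)_{[i,j]}=\beta_{i,j}(\widetilde F)=\dim_\Bbbk\Ho_i(\widetilde D\otimes_SK)_j.
\]
In particular, $\beta(D)$ does not depend on $F$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Choose finite graded free resolutions of $\Image\partial$ and $\Ho(D)$. Two applications of the Horseshoe Lemma give a finite graded free resolution $L_\bullet$ of $D$ with a chain endomorphism $\partial'$ which lifts $\partial$ and has square zero. This is the Cartan--Eilenberg construction. Shift the degrees of $L_q$ by $[q,0]$, and give $F=\bigoplus_qL_q$ the differential which on $L_q$ is the differential of $L_\bullet$ plus $(-1)^q\partial'$. Since $L_\bullet$ is a finite resolution, the augmentation $F\to D$ is a quasi-isomorphism.

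Suppose that $u\in F$ is homogeneous and $\partial u\notin\fm F$. The residues of $u$ and $\partial u$ in $F/\fm F$ are linearly independent, as one sees by applying $\partial$ to a relation. Hence $u,\partial u$ are part of a homogeneous basis. Let $\varphi\colon F\to S$ be the coordinate function belonging to $\partial u$. The map
\[
 x\longmapsto\varphi(\partial x)\,u+\varphi(x)\,\partial u
\]
has degree zero, commutes with $\partial$, and retracts $F$ onto the contractible differential module $Su\oplus S\partial u$. Its kernel is graded free of smaller rank, and the inclusion of the kernel into $F$ is a quasi-isomorphism. After finitely many such steps we have $\partial F\subseteq\fm F$.

(ii) The condition $\partial F\subseteq\fm F$ says that each differential of $\widetilde F$ vanishes modulo $\fm$. This gives the first equality. For the second, consider
\[
 \widetilde D\otimes_SK\longleftarrow\widetilde F\otimes_SK\longrightarrow\widetilde F\otimes_S\Bbbk.
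\]
The left map is a quasi-isomorphism because $K$ is a bounded complex of free modules. The right map is one because the cone of $K\to\Bbbk$ is bounded and exact, and the terms of $\widetilde F$ are flat.
\end{proof}

The argument for the second equality applies to any quasi-isomorphism $F\to D$ with $F$ graded free, of finite rank or not. So $\beta(D)$ is also the vector defined in \cite{BE} by means of free flag resolutions.

\begin{Lemma}\label{lem:caps}
Let $C$ be a free complex with finite length homology, and let $l$ be an integer. There are free complexes $U$ and $V$ with finite length homology such that:
\begin{enumerate}
\item $V$ agrees with $C$ in degrees $\leqslant l$, and $V_i=0$ for $i\gg0$.
\item $U$ agrees with $C$ in degrees $\geqslant l$, and $U_i=0$ for $i\ll0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Replace the part of $C$ above degree $l$ by a finite graded free resolution of $\Ker(C_l\to C_{l-1})$. The result is exact in degrees $\geqslant l$ and has the homology of $C$ in lower degrees.

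(ii) We first show that $(-)^*=\Hom_S(-,S)$ preserves free complexes with finite length homology. If $\mathfrak p\neq\fm$ is a prime ideal, then $C_{\mathfrak p}$ is an exact complex of free modules over a ring of global dimension at most $n$. Its cycle modules are $n$'th syzygies, hence projective. So $C_{\mathfrak p}$ is split exact, and so is $(C^*)_{\mathfrak p}$. The homology modules of $C^*$ are therefore finitely generated and supported at $\fm$.

Now apply (i) to $C^*$ and $-l$, and dualise the result.
\end{proof}

\begin{Lemma}\label{lem:finite}
Only finitely many pure vectors have support in a given finite subset of $\Gamma$.
\end{Lemma}

\begin{proof}
Set $\gamma_i=[p+i,d_i]$. The class $\gamma_{i+1}-\gamma_i=[1,d_{i+1}-d_i]$ determines $d_{i+1}-d_i$. Hence $(\gamma_0,\dots,\gamma_n)$ determines the weights of $d$, and thereby $\pi(p,d)$.
\end{proof}

The rest of the section prepares for Theorem \ref{thm:fan}. For functions $\mu,P$ on $\BZ$ with $\mu$ finitely supported, write $\langle\mu,P\rangle=\sum_j\mu(j)P(j)$. A list of functions on $\BZ$ is \emph{ordered} if $x\leqslant y$ whenever $x$ is in the support of one member and $y$ in the support of a later member.

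A \emph{table} is a list $\mu=(\mu_0,\dots,\mu_n)$ of finitely supported functions $\BZ\to\BR_{\geqslant0}$, called its columns. Its \emph{sum} is $\sum_i\mu_i$ and its \emph{alternating sum} is $\sum_i(-1)^i\mu_i$. It is \emph{balanced} if it satisfies the Herzog--K\"uhl equations
\[
 \sum_i(-1)^i\langle\mu_i,P\rangle=0\quad\text{for each real polynomial $P$ of degree $<n$.}
\]
A degree sequence $d$ gives a table $\tau(d)$ with columns $w_i(d)\delta_{d_i}$ and sum $\pi(d)$. It is balanced, since $\sum_i(-1)^{n-i}w_i(d)P(d_i)$ is the $n$'th divided difference of $P$.

\begin{Lemma}\label{lem:signs}
Let $\mu$ be a balanced ordered table whose alternating sum $c$ is non-zero. Then there are integers $e_0<\dots<e_n$ with $e_i\in\supp\mu_i$.
\end{Lemma}

\begin{proof}
If $c$ had fewer than $n$ sign changes, some polynomial $P$ of degree $<n$ would have the same sign as $c$ at each point of $\supp c$. This would contradict $\langle c,P\rangle=0$. So $c$ has alternating signs at some points $e_0<\dots<e_n$. Choose $k_i$ such that $e_i\in\supp\mu_{k_i}$ and $(-1)^{k_i}$ is the sign of $c(e_i)$. The $k_i$ increase weakly because $\mu$ is ordered, and they alternate in parity. Hence $k_i=i$.
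\end{proof}

\begin{Remark}\label{rmk:cuts}
Let $\beta\colon\BZ\to\BR_{\geqslant0}$ be finitely supported with total mass $B>0$. Let $q\colon[0,B)\to\BZ$ be the weakly increasing, right continuous step function which takes each value $j$ on an interval of length $\beta_j$. Ordered tables with sum $\beta$ correspond to \emph{cut points}
\[
 0=y_0\leqslant y_1\leqslant\dots\leqslant y_{n+1}=B,
\]
where $\mu_i(j)$ is the length of $q^{-1}(j)\cap[y_i,y_{i+1})$.

The Hobby--Rice Theorem \cite{HR} says that, given $n$ integrable real functions on an interval, there are such cut points with $\sum_i(-1)^i\int_{y_i}^{y_{i+1}}f=0$ for each of the functions $f$. Applying it to $1,q,\dots,q^{n-1}$ shows that $\beta$ is the sum of a balanced ordered table.
\end{Remark}

\section{Main theorems}\label{sec:main}

This section first proves Theorem \ref{thm:rays} by an averaging argument of F{\o}lner type. It then shows the existence and uniqueness of sorted decompositions, which gives Theorem \ref{thm:fan}.

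\begin{proof}[Proof of Theorem \ref{thm:rays}]
For a finitely supported function $b$ on $\BZ^2$, let $\Phi(b)$ be the function on $\Gamma$ given by $\Phi(b)_\gamma=\sum_{[i,j]=\gamma}b_{i,j}$. The linear map $\Phi$ sends the tables in Theorem \ref{thm:quoted}(ii) to the pure vectors.

(i) Let $F\to D$ be a minimal resolution and set $C=\widetilde F$. By Proposition \ref{pro:minimal}, this is a free complex with finite length homology, and
\begin{equation}\label{equ:unfolded}
 \beta_{i,j}(C)=\beta(D)_{[i,j]}.
\end{equation}
Let $\sigma$ reindex complexes by $((\sigma G)_i)_j=(G_{i-m})_{j-a}$, without changing any signs. Then $\sigma C=C$.

By Lemma \ref{lem:caps}, choose $U$ agreeing with $C$ in degrees $\geqslant-1$ and $V$ agreeing with $C$ in degrees $\leqslant1$. For $N\geqslant1$, the complex $\sigma^NV$ agrees with $C$ in degrees $\leqslant Nm+1$. Hence there is a bounded free complex $G^N$ which agrees with $U$ in degrees $\leqslant Nm+1$ and with $\sigma^NV$ in degrees $\geqslant-1$. In homological degree $i$, it has the same homology and Betti numbers as
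\[
 U\ \text{ if } i<0,\qquad C\ \text{ if } 0\leqslant i<Nm,\qquad\sigma^NV\ \text{ if } i\geqslant Nm.
\]
In particular, $G^N$ has finite length homology.

Each element of $\Gamma$ has exactly $N$ representatives $(i,j)$ with $0\leqslant i<Nm$, and $\Phi$ is invariant under translation by $(m,a)$. So Equation \eqref{equ:unfolded} gives
\[
 \Phi\big(\beta(G^N)\big)=N\beta(D)+c,
\]
where
\[
 c=\sum_{i<0,\;j}\beta_{i,j}(U)\,\delta_{[i,j]}+\sum_{i\geqslant0,\;j}\beta_{i,j}(V)\,\delta_{[i,j]}
\]
is finitely supported and independent of $N$.

By Theorem \ref{thm:quoted}(ii), the vector $\beta(D)+c/N$ is a non-negative combination of pure vectors. Since pure vectors are non-negative, those which occur are supported in the finite set $\Sigma=\supp\beta(D)\cup\supp c$. By Lemma \ref{lem:finite}, the pure vectors supported in $\Sigma$ span a finitely generated cone in $\BR^\Sigma$. Such a cone is closed, so it contains the limit $\beta(D)$.

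By Carath\'eodory's Theorem, $\beta(D)$ is a non-negative combination of linearly independent pure vectors. The coefficients are rational because all the vectors are rational.

(ii) Take the module $M$ of Theorem \ref{thm:quoted}(i), place $M_j$ in degree $[p,j]$, and set $\partial=0$. The direct sum of the terms in the minimal free resolution of $M$ is a minimal resolution in the sense of Definition \ref{def:A}, when the degree $j$ part of the $i$'th term is placed in degree $[p+i,j]$. So $\beta(M)$ is a positive multiple of $\pi(p,d)$.
\end{proof}

The next proof applies the greedy algorithm of \cite{BS} to the table from Remark \ref{rmk:cuts}. The point is that the inequalities \eqref{equ:polygon} prevent the algorithm from getting stuck.

\begin{Proposition}\label{pro:existence}
Let $\beta\colon\BZ\to\BR_{\geqslant0}$ be finitely supported and satisfy \eqref{equ:polygon} for all integers $j,r_1,\dots,r_{n-1}$. Then $\beta=\sum_s\lambda_s\pi(d^s)$ for a sorted list $d^1,\dots,d^t$ and positive real numbers $\lambda_s$.
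\end{Proposition}

\begin{proof}
We may assume $\beta\neq0$. Then $\supp\beta$ has at least $n+1$ elements. Otherwise we could pick $j\in\supp\beta$ and integers $r_k\neq j$ covering the rest of the support, and \eqref{equ:polygon} would fail.

By Remark \ref{rmk:cuts}, there is a balanced ordered table $\mu$ with sum $\beta$. Starting from $t=0$, we construct decompositions into tables
\[
 \mu=\nu+\rho,\qquad\nu=\sum_{s=1}^t\lambda_s\tau(d^s),
\]
such that the $\lambda_s$ are positive, the degree sequences $d^1\leqslant\dots\leqslant d^t$ are distinct and increase termwise, and the list
\begin{equation}\label{equ:list}
 \nu_0,\rho_0,\nu_1,\rho_1,\dots,\nu_n,\rho_n
\end{equation}
is ordered. Both $\nu$ and $\rho$ are then balanced and ordered. We claim:
\begin{equation}\label{equ:claim}
 \text{if $\rho\neq0$, then all $\rho_i\neq0$ and the integers $\min\supp\rho_i$ increase strictly.}
\end{equation}

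Granting this, set $d^{t+1}_i=\min\supp\rho_i$ and move the largest possible multiple of $\tau(d^{t+1})$ from $\rho$ to $\nu$. The list \eqref{equ:list} stays ordered. At least one of the entries $\rho_i(d^{t+1}_i)$ becomes zero, so no degree sequence is repeated and the process ends with $\rho=0$. The resulting list of degree sequences is sorted because $\mu$ is ordered.

Suppose that \eqref{equ:claim} fails. We derive a contradiction in two steps.

Step 1: We find an index $i<n$, an integer $j$, and integers $r_k\neq j$ for $k\in\{0,\dots,n\}\setminus\{i,i+1\}$, with the following properties.
\begin{itemize}
\item $j=\min\supp\rho_i=\min\supp\rho_{i+1}$.
\item The members of \eqref{equ:list} up to and including $\nu_k$ are supported in $(-\infty,r_k]$, and the remaining members in $[r_k,\infty)$.
\end{itemize}

First let $t\geqslant1$. There are $i<i'$ such that $\supp\rho_i$ and $\supp\rho_{i'}$ have the same minimum $j$. If no column of $\rho$ is zero, this is the failure of \eqref{equ:claim}. If some column is zero, then the alternating sum of $\rho$ vanishes by Lemma \ref{lem:signs}, so the least point occurring in a column of $\rho$ occurs in at least two columns. Since \eqref{equ:list} is ordered, $\nu_k$ is supported at $j$ for $i<k\leqslant i'$. Thus $d^t_k=j$ for these $k$, which forces $i'=i+1$. Now $r_k=d^t_k=\max\supp\nu_k$ has the required properties.

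Next let $t=0$, so $\rho=\mu$. Suppose that the alternating sum of $\mu$ is zero. Then each point of $\supp\beta$ occurs in at least two columns, so it equals $\max\supp\mu_k$ for some $k<n$. This is impossible since there are at least $n+1$ points. Hence Lemma \ref{lem:signs} provides $e_0<\dots<e_n$. All columns are non-zero, and the weakly increasing integers $r_k=\min\supp\mu_k$ satisfy
\[
 r_k\leqslant e_k<e_{k+1}\leqslant r_{k+2}.
\]
The failure of \eqref{equ:claim} gives $r_i=r_{i+1}=:j$ for some $i$, and the displayed inequalities show that no other $r_k$ equals $j$.

Step 2: We show that the data from Step 1 violate \eqref{equ:polygon}.

Since \eqref{equ:list} is ordered, $\rho_i$ and $\nu_{i+1}$ vanish away from $j$. Consider the polynomial
\[
 P(x)=\prod_{k\neq i,i+1}(r_k-x)
\]
of degree $n-1$. On $\supp\nu_l$, the factors with $k<l$ are $\leqslant0$ and the others are $\geqslant0$. On $\supp\rho_l$, the factors with $k\leqslant l$ are $\leqslant0$ and the others are $\geqslant0$. Counting factors gives
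\[
 (-1)^lP=\begin{cases}\phantom{-}|P|&\text{on $\supp\nu_l$ for $l\neq i+1$, and on $\supp\rho_l$ for $l=i$,}\\ -|P|&\text{on $\supp\nu_l$ for $l=i+1$, and on $\supp\rho_l$ for $l\neq i$.}\end{cases}
\]
As $\nu$ and $\rho$ are balanced, it follows that
\[
 \sum_l\langle\nu_l,|P|\rangle=2\langle\nu_{i+1},|P|\rangle,\qquad\sum_l\langle\rho_l,|P|\rangle=2\langle\rho_i,|P|\rangle.
\]
Adding these equations gives
\[
 \langle\beta,|P|\rangle=2\big(\nu_{i+1}(j)+\rho_i(j)\big)|P(j)|<2\beta_j|P(j)|,
\]
where the inequality is strict because $\rho_{i+1}(j)>0$ and $P(j)\neq0$. This contradicts \eqref{equ:polygon}.
\end{proof}

\begin{Proposition}\label{pro:uniqueness}
A function $\beta$ has at most one expression $\sum_s\lambda_s\pi(d^s)$ with $d^1,\dots,d^t$ sorted and the $\lambda_s$ positive real numbers.
\end{Proposition}

\begin{proof}
We may assume $\beta\neq0$. An expression gives a balanced ordered table $\mu=\sum_s\lambda_s\tau(d^s)$ with sum $\beta$, and this table determines the expression. Indeed, $d^1_i=\min\supp\mu_i$. Moreover, there is an $i$ with $d^s_i>d^1_i$ for all $s\geqslant2$, so $\lambda_1=\min_i\mu_i(d^1_i)/w_i(d^1)$. The remaining terms are recovered by induction.

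Suppose that two expressions give different tables $\mu,\mu'$, with cut points $y_k,y'_k$ as in Remark \ref{rmk:cuts}. Let $i\geqslant1$ be least with $y_i\neq y'_i$. By symmetry, assume $y_i<y'_i$.

Let $\varepsilon$ be the function on $[0,B)$ with value $(-1)^k$ on $[y_k,y_{k+1})$, and define $\varepsilon'$ likewise. Set
\[
 \eta_k(j)=\int_{q^{-1}(j)\cap[y_k,y_{k+1})}|\varepsilon-\varepsilon'|.
\]
This is an ordered table. Since $\varepsilon-\varepsilon'=\varepsilon|\varepsilon-\varepsilon'|$, its alternating sum is the difference of those of $\mu$ and $\mu'$, so it is balanced. We have $\eta_0=0$ because $y_1\leqslant y'_1$. By Lemma \ref{lem:signs}, the tables $\mu$ and $\mu'$ therefore have the same alternating sum. They also have the same sum, so
\begin{equation}\label{equ:parity}
 \sum_{k\equiv i-1\ (\mathrm{mod}\ 2)}\mu_k=\sum_{k\equiv i-1\ (\mathrm{mod}\ 2)}\mu'_k.
\end{equation}

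Evaluate at $j=q(y_i)=\min\supp\mu_i=d^1_i$. For $k<i-1$ we have $\mu_k=\mu'_k$. We have $\mu_{i-1}(j)<\mu'_{i-1}(j)$ because $y_{i-1}=y'_{i-1}$ and $y_i<y'_i$. For $k>i$ we have $\mu_k(j)=0$ because $d^1_k>j$. This contradicts \eqref{equ:parity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fan}]
(i) $\Rightarrow$ (ii): The inequalities are linear in $\beta$, so by Theorem \ref{thm:rays}(i) we may assume $\beta=\pi(d)$. Set $P(x)=\prod_k(x-r_k)$. Then \eqref{equ:polygon} follows from $\sum_i(-1)^iw_i(d)P(d_i)=0$ and the triangle inequality.

(ii) $\Rightarrow$ (iii): Proposition \ref{pro:existence} gives an expression with real coefficients. Its vectors $\pi(d^s)$ are linearly independent. Indeed, sublists of sorted lists are sorted, so the positive and negative parts of a relation would contradict Proposition \ref{pro:uniqueness}. Hence the coefficients are rational.

(iii) $\Rightarrow$ (i): Clear denominators and take a direct sum of the differential modules from Theorem \ref{thm:rays}(ii).

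Uniqueness is Proposition \ref{pro:uniqueness}.
\end{proof}

\section{Torus actions}\label{sec:torus}

This section deduces Theorems \ref{thm:torus} and \ref{thm:bound}. We set
\[
 \Bbbk=\BQ,\qquad(m,a)=(2,1),
\]
and identify $\Gamma$ with $\BZ$ by $[i,j]\mapsto2j-i$. The variables now have degree $2$ and $\partial$ has degree $1$. So differential modules of type $(2,1)$ are the finitely generated differential graded modules over $S=\Ho^*(BT;\BQ)$. Weights are unchanged when a degree sequence is translated, so the pure vectors are precisely the $\theta(s,d)$ with $s\in\BZ$.

\begin{proof}[Proof of Theorem \ref{thm:torus}]
(i) We use the minimal Hirsch--Brown model; see \cite{AP}. It is the graded free module $F=S\otimes_\BQ\Ho^*(X;\BQ)$ with an $S$-linear differential of degree $1$, such that $\partial F\subseteq\fm F$ and $\Ho(F)\cong\Ho^*_T(X;\BQ)$. Since the stabilisers are finite, $\Ho^*_T(X;\BQ)\cong\Ho^*(X/T;\BQ)$ is finite dimensional.

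The identity is a minimal resolution of $F$, so $\beta(F)=b(X)$, and Theorem \ref{thm:rays}(i) applies. Only vectors with $s\geqslant0$ can occur, because $b(X)$ vanishes in negative degrees.

(ii) By Theorem \ref{thm:rays}(ii), there are an integer $q\geqslant1$ and a finite length graded module $M$ with zero differential such that $\beta(M)=qb$. It is concentrated in degrees $\geqslant2$. Choose $e\geqslant2$ such that each $x_i^e$ annihilates $M$, and form the square zero extension
\[
 A_N=S/(x_1^e,\dots,x_n^e)\oplus M^{\oplus N}.
\]
This is a finite dimensional graded commutative algebra with $A_N^0=\BQ$ and $A_N^1=0$. By Sullivan's realisation theory, $(A_N,0)$ is a rational model of a simply connected finite CW complex $Y_N$; see \cite[secs.\ 9 and 17]{FHT}.

Non-zero multiples of the classes $x_i\in\Ho^2(Y_N;\BQ)$ are integral, so they define a principal $T$-bundle $X_N\to Y_N$. Its total space is a finite free $T$-CW complex, and the Koszul complex on $x_1,\dots,x_n$ over $A_N$ is a model of it; see \cite[sec.\ 15]{FHT}. Proposition \ref{pro:minimal}(ii) gives
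\[
 b(X_N)=\beta(A_N)=\beta\big(S/(x_1^e,\dots,x_n^e)\big)+Nqb.\qedhere
\]
\end{proof}

Theorem \ref{thm:torus} reduces lower bounds to an estimate for pure vectors. We obtain it by testing against polynomials of small degree, a standard device for bounding the order of vanishing of a polynomial at $1$; compare \cite{BEK}.

\begin{Lemma}\label{lem:estimate}
Let $d$ be a degree sequence with $d_0=0$, and let $L\geqslant d_n$ be an integer. Write $w_i=w_i(d)$, and set $R_k=\prod_{l=1}^k\frac{L+l}{L+1-l}$ for $0\leqslant k\leqslant n$. Then
\[
 \Big(\sum_iw_i\Big)^2\geqslant2R_nw_0^2\qquad\text{and}\qquad R_n\geqslant\exp\Big(\frac{2n^2}{2L+1}\Big).
\]
\end{Lemma}

\begin{proof}
Note that $L\geqslant n$. Let $\Delta$ be the forward difference operator. For $0\leqslant k<L$, the discrete Chebyshev polynomial $t_k(x)=k!\,\Delta^k\big[\binom xk\binom{x-L}k\big]$ has degree $k$. By \cite[sec.\ 2.8]{Szego}, these polynomials are orthogonal on $\{0,\dots,L-1\}$ and
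\[
 \sum_{x=0}^{L-1}t_k(x)^2=\frac{L}{2k+1}\prod_{l=1}^k(L^2-l^2).
\]
When $\Delta^k$ is expanded at $x=-1$, only one term is non-zero, since $\binom xk=0$ for $0\leqslant x<k$. This gives $|t_k(-1)|=\prod_{l=1}^k(L+l)$. After translating and normalising, we get polynomials $P_k$ of degree $k$ which are orthonormal on $\{1,\dots,L\}$ and, for $k<n$, satisfy
\[
 P_k(0)^2=\frac{2k+1}{L}\prod_{l=1}^k\frac{L+l}{L-l}=R_{k+1}-R_k.
\]

Let $c$ be the alternating sum of $\tau(d)$. As $\tau(d)$ is balanced, $\sum_{j=1}^Lc(j)P_k(j)=-w_0P_k(0)$ for $k<n$. Bessel's inequality yields
\[
 \sum_iw_i^2=w_0^2+\sum_{j=1}^Lc(j)^2\geqslant w_0^2\Big(1+\sum_{k<n}P_k(0)^2\Big)=R_nw_0^2.
\]
The weights of even index have the same sum as those of odd index. Hence $\sum_iw_i^2\leqslant\frac12(\sum_iw_i)^2$, and the first inequality follows.

For the second, use $\log\frac{u+z}{u-z}\geqslant\frac{2z}{u}$ with $u=2L+1$ and $z=2l-1$, and sum over $l=1,\dots,n$.
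\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Write $b(X)$ as in Theorem \ref{thm:torus}(i), and let $\lambda_d\theta(0,d)$ be the non-zero terms with $s=0$. Only these contribute in degree $0$, so
\begin{equation}\label{equ:reduction}
 \sum_d\lambda_dw_0(d)=\dim\Ho^0(X;\BQ)\geqslant1,\qquad\dim\Ho^*(X;\BQ)\geqslant\sum_d\lambda_d\sum_iw_i(d).
\end{equation}
Each $d$ which occurs satisfies $2d_n-n\leqslant h$. Hence $n\leqslant d_n\leqslant n+r$, and in particular $r\geqslant0$.

(i) Apply Lemma \ref{lem:estimate} with $L=n+r$. Then $R_n=\binom{2n+r}{n}/\binom{n+r}{n}$ and $2L+1\leqslant h+n+1$, so \eqref{equ:reduction} gives both inequalities.

(ii) We use the following case of a theorem of Erman \cite[thm.\ 1.2]{Erman}, stated for the $\BZ$-grading of $S$. Let $M\neq0$ be a finite length graded module generated in degree $0$, and let $d_1$ be the least degree of a first syzygy. If the regularity of $M$ is at most $2d_1-2$, then its total Betti numbers satisfy $\beta_i(M)\geqslant\binom ni\beta_0(M)$ for all $i$.

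If $d$ occurs in \eqref{equ:reduction}, then $X$ has cohomology in the odd degree $2d_1-1$. So $g$ exists and $g\leqslant2d_1-1$. The assumption $h-n<2g$ gives
\[
 d_n-n\leqslant r\leqslant g-1\leqslant2d_1-2.
\]
The module from Theorem \ref{thm:quoted}(i) has regularity $d_n-n$, so Erman's theorem shows $\sum_iw_i(d)\geqslant2^nw_0(d)$. Now use \eqref{equ:reduction}.
\end{proof}

\appendix

\section{One and two variables}\label{app:small}

This appendix spells out the results for differential modules of degree zero when $n\leqslant2$.

Let $n=1$, the case treated in \cite{Banks}. Up to scalars, the pure vectors are $\delta_j+\delta_l$ with $j\neq l$. The inequalities \eqref{equ:polygon} say that no entry of $\beta$ exceeds half of the total. The sorted decomposition cuts $\beta$ at its median and matches the lower half with the upper half, in increasing order. Here $S$ is hereditary, so a differential module is quasi-isomorphic to its homology; compare \cite[thm.\ E]{HJ}. Theorem \ref{thm:rays} then reduces to the statement for modules.

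For $n=2$, the homology no longer determines the Betti vector. Let $S=\Bbbk[x,y]$ and let $D$ be the direct sum of the terms in the following complex, which is also considered in \cite{EE}:
\[
 S(-4)\xrightarrow{\left(\begin{smallmatrix}y\\-x\end{smallmatrix}\right)}S(-3)^2\xrightarrow{\left(\begin{smallmatrix}xy&y^2\\-x^2&-xy\end{smallmatrix}\right)}S(-1)^2\xrightarrow{\left(\begin{smallmatrix}x&y\end{smallmatrix}\right)}S.
\]
In degrees $0,\dots,4$ we have $\beta(D)=(1,2,0,2,1)$. The homology is $\Bbbk\oplus\Bbbk(-2)$, whose Betti vector is $(1,2,2,2,1)$. The sorted decomposition of Theorem \ref{thm:fan} is
\[
 \beta(D)=3\,\pi\big((0,1,3)\big)+3\,\pi\big((1,3,4)\big).
\]
By contrast, no positive multiple of $\delta_0+\delta_1+\delta_2$ is the Betti vector of a differential module of degree zero with finite length homology, since \eqref{equ:polygon} fails for $j=2$ and $r_1=0$.

\end{document}
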